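# Counting domino tilings in polynomial time: polyominoes with holes, given by their corners

Claude

*Autonomous unpublished manuscript*

**Abstract.** For polyominoes $\Omega\subset\{1,\dots,N\}^2$ that are specified by the binary coordinates of their $n$ corners, and that may have any number of holes, we study the computation of the number $Z(\Omega)$ of domino tilings. We prove that $\log Z(\Omega)$ can be computed deterministically to accuracy $\varepsilon$ in time polynomial in $n$, $\log N$ and $\log(1/\varepsilon)$. Methods that work with the individual cells take exponential time on such input. The proof combines a compression of Kasteleyn's determinant on geometric meshes, a lower bound for $Z(\Omega)$ from spanning forests, and an entrywise analysis of the transfer matrix of long corridors.

## 1. Introduction

Domino tilings of planar regions are the standard example of objects that can be counted efficiently. By the work of Kasteleyn [8] and of Temperley and Fisher [17], their number is a determinant, and nested dissection [12] speeds up its evaluation. The resulting cost is polynomial in the *area* of the region. A region with few corners has a much shorter description, however, and measured against that description the cost is exponential.

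For the *decision* problem, this gap has been closed in several stages. Thurston [18] decided tileability of simply connected regions in time nearly linear in the area. Pak, Sheffer and Tassy [14] replaced the area by the perimeter. Aamand, Abrahamsen, Ahle and Rasmussen [1] then gave an algorithm that is polynomial in the number of corners and admits holes.

We know of no corresponding result for the *counting* problem. Kenyon [9] obtained asymptotic formulas for dilations of a fixed polygon whose corners obey the Temperleyan parity condition; see also [5, 7] for related Laplacian determinants. Such formulas do not reach arbitrary accuracy on a given region, whose side lengths may have many different orders of magnitude. Fast solvers for difference equations compress Schur complements to high accuracy, see, e.g., [4], but their cost still grows like a power of $N$.

The present work gives a polynomial time algorithm for the counting problem, with no condition on parities, holes or aspect ratios.

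### 1.1. The counting problem

A *cell* is a point of $\mathbb Z^2$, pictured as a unit square. It is *black* if the sum of its coordinates is even, and *white* otherwise. A *polyomino* is a set $\Omega\subset\{1,\dots,N\}^2$, $N\ge2$, which need not be connected. Its domino tilings are the perfect matchings of the grid graph induced on $\Omega$.

A *corner* is a $2\times2$ block of cells in which membership in $\Omega$ depends on both coordinates. The input is the list of the $n$ corners, with their membership patterns. Since $Z(\Omega)$ can have of the order of $N^2$ digits, it cannot be written down in polynomial time. The task is therefore to decide whether $Z(\Omega)=0$ and, if not, to find for given $\varepsilon\in(0,1/2)$ a rational number $\zeta$ with

$$|\zeta-\log Z(\Omega)|\le\varepsilon. \tag{1.1}$$

This determines $Z(\Omega)$ with *relative* error $O(\varepsilon)$.

### 1.2. Geometric preliminaries

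A *run* is a maximal set of consecutive columns (or rows) with the same cross-section. There are at most $n+1$ runs in each direction.

A rectangle is *fat* if the ratio of its sides is at most $3$. We write $\kappa(\Omega)$ for the least number of fat rectangles that partition $\Omega$. Note that $n\le4\kappa(\Omega)$.

A horizontal *pipe* is a rectangle in $\Omega$ such that the cells directly above and below it are not in $\Omega$. Its *aspect ratio* is its number of columns divided by its number of rows. Vertical pipes are defined likewise.

A *wire* is a horizontal or vertical lattice segment of odd length at least $3$ whose two ends, and no other points, lie in $\Omega$. A *wired polyomino* $(\Omega,F,a)$ consists of $\Omega$, a set $F$ of disjoint wires, and weights $a\in\mathbb R^F$. For $S\subset F$ let $U(S)$ be the set of ends of the wires in $S$, and let $a(S)=\sum_{f\in S}a_f$. We set

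$$Z(\Omega,F,a):=\sum_{S\subset F}e^{a(S)}Z(\Omega\setminus U(S)).$$

### 1.3. Contributions

Our principal result, Theorem 6.1, achieves (1.1) in time polynomial in $n$, $\log N$ and $\log(1/\varepsilon)$. Three difficulties have to be overcome.

First, the Kasteleyn matrix $H$ is exponentially large. We reduce the regularized determinant $\det(H+im)$ to determinants of polynomial size. The tool is piecewise polynomial approximation on geometric meshes, which resolves boundary layers of all widths at once; see Melenk [13] and Banjai, Melenk and Schwab [2]. A related use of geometric grids appears in [6].

Second, removing the regularization requires a lower bound for the smallest singular value of $H$. In the absence of parity conditions, $H$ is not governed by a Laplacian alone. We obtain the bound from a lower estimate for $Z(\Omega)$, using Temperley's correspondence between tilings and forests [10].

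Third, this bound degenerates in long pipes. We replace each long pipe by a few weighted wires, at the price of a small relative error.

### 1.4. Outline of this paper

Section 2 collects facts on partitions, tileability and Kasteleyn matrices. Section 3 treats the regularized determinant. Section 4 proves the lower bound and solves the problem in the absence of long pipes. Section 5 is devoted to a single pipe. Section 6 assembles these results into the main theorem. Appendix A contains a univariate approximation result, and Appendix B a lemma on large weights.

### 1.5. Notation

The letters $C,c>0$ denote absolute constants, and $\operatorname{poly}$ denotes a polynomial with absolute coefficients. All of these may change from line to line. We write $x=ye^{\pm\eta}$ for $e^{-\eta}y\le x\le e^\eta y$. Time means bit operations. The *compression* of a symmetric matrix $B$ to a subspace is $\Pi B\Pi$, acting on that subspace, where $\Pi$ is the orthogonal projection.

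## 2. Partitions. Tileability. Kasteleyn matrices

### 2.1. Fat rectangles and pipes

**Lemma 2.1.** *Let $A>1$.*

1. *If all pipes have aspect ratio at most $A$, then $\kappa(\Omega)\le CAn^3\log N$.*
2. *Deleting a cell increases $n$ by at most $4$ and $\kappa$ by at most $C\log N$.*
3. *The maximal pipes of aspect ratio greater than $A$ are disjoint, and there are at most $2n$ of them.*

*Proof.* (1) Start from a square of side $3N$ with $\Omega$ in its middle. A box with longer side $L$ is cut if it has a corner in its interior and $L\ge12(n+1)$. We cut the longer side in its middle third, at distance at least $L/(12(n+1))$ from the coordinates of all corners. All boxes remain fat. There are $O(\log N)$ generations, and at most $n$ boxes are cut in each.

A final box with $L<12(n+1)$ has $O(n^2)$ cells. Any other final box meets $\Omega$ in at most $n+1$ parallel strips. Each strip is a pipe, or abuts on a parallel side of the box and then has width at least $L/(12(n+1))$. It thus splits into $O(A+n)$ fat rectangles.

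(2) Repeatedly bisect the longer side of the rectangle that contains the cell.

(3) Two maximal parallel pipes that meet coincide. If two perpendicular pipes meet, the length of each is at most the width of the other, so one of them has aspect ratio at most $1$. Finally, a maximal horizontal pipe has a corner at its left end, and a corner serves at most one such pipe. ∎

### 2.2. Shortening of runs

The next lemma is a version of the truncation of long edges in [1]. We include a short proof.

**Lemma 2.2.** *Let $\Omega$ have at most $n$ corners and $8n+2$ consecutive identical columns. Let $\Omega^+$ arise by inserting two more such columns. Then $\Omega^+$ is tileable if and only if $\Omega$ is.*

*Proof.* Given a tiling of $\Omega$, cut between two of the identical columns and insert the new ones. In each row, replace a severed domino by two horizontal dominoes, or else add one horizontal domino. This tiles $\Omega^+$.

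Suppose $\Omega$ is not tileable. By Hall's theorem there is a set $B$ of cells of one color, say black, with fewer than $|B|$ neighbors. Let $Y$ consist of $B$ and its neighbors, and let $\nu$ be the number of grid edges from $Y$ to $\Omega\setminus Y$. Let $\partial_b$ and $\partial_w$ count the unit boundary segments of $\Omega$ at black and at white cells of $Y$. Counting the four sides of each cell gives
$$0<4(|B|-|Y\setminus B|)=\partial_b-\partial_w-\nu .$$
Along a straight side of $\Omega$, each black cell of $Y$ is followed by a white cell of $Y$, unless it is the last cell. There are at most $2n$ sides, so $\nu<2n$.

Hence two adjacent columns among the $8n+2$ are touched by none of the $\nu$ edges. Duplicating these columns, together with their part of $Y$, yields a violation of Hall's condition in $\Omega^+$. ∎

The *shortened* polyomino $\Omega^-$ is obtained by deleting an even number of columns or rows from the interior of every long run, so that $8n+2$ or $8n+3$ remain. It has $O(n^2)$ rows and columns, and it is tileable if and only if $\Omega$ is.

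### 2.3. Kasteleyn matrices

Define operators on functions on $\mathbb Z$ by
$$(Xf)(x)=(-1)^x\bigl(f(x+1)-f(x-1)\bigr),\qquad(\sigma f)(x)=(-1)^xf(x).$$
They are symmetric and anticommute. We write $X_I$ for the restriction of $X$ to a set $I$, and $H^0_\Omega$ for the restriction of $X\otimes1+\sigma\otimes X$ to $\Omega$.

The signs of this operator multiply to $-1$ around every unit square. By Pick's formula, they multiply to $(-1)^{l-1+\nu}$ around a cycle of length $2l$ that encloses $\nu$ lattice points. Kasteleyn's theorem [8] states that the signed biadjacency determinant is, up to sign, the weighted number of perfect matchings, provided that the product is $(-1)^{l-1}$ for every cycle in the superposition of two perfect matchings.

Given $(\Omega,F,a)$, consider the plane graph formed by the grid graph of $\Omega$ and the wires. Give the first edge of each wire $f$ the weight $e^{a_f}$. In each bounded face that contains an odd number of lattice points, choose one such point $(x_0,y_0)$. Reverse the signs of the edges $\{(x_0,y),(x_0+1,y)\}$ for $y>y_0$; we call this set of edges a *ray*. A cycle in the superposition of two perfect matchings encloses an even number of vertices, so Kasteleyn's condition now holds.

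Eliminating the interior vertices of the wires gives a symmetric matrix $H$ on $\mathbb R^\Omega$ with
$$|\det H|=Z(\Omega,F,a)^2. \tag{2.1}$$
It differs from $H^0_\Omega$ by the signs on the rays and by a symmetric pair of entries $\pm e^{a_f}$ for each wire. The rays and signs are found in polynomial time, using the blocks into which the lines through corners and wire ends cut the plane.

## 3. Compression of the regularized determinant on geometric meshes

Throughout this section, $m\in(0,1]$ is rational and $p\ge C\log(N/m)$ is a polynomial degree. For symmetric matrices $X_1,X_2$ we set
$$\Phi(X_1,X_2):=\tfrac12\log\det\bigl(X_1^2\otimes1+1\otimes X_2^2+m^2\bigr).$$

### 3.1. A single band

Let $I$ be an interval of at most $N$ integers. Bisect it until every piece $[\alpha,\beta]$ satisfies
$$\beta-\alpha\le\min\{\alpha-\min I,\ \max I-\beta\}.$$
This *geometric mesh* has $O(\log N)$ pieces. Let $\mathcal P_I$ be the space of functions that are polynomials of degree at most $p$ on the even points, and on the odd points, of each piece. It is invariant under $\sigma$ and contains the *end vectors*, i.e., the unit vectors at the two ends of $I$.

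Let $\widehat X_I$ be the compression of $X_I$ to $\mathcal P_I$. In a monomial basis, its matrix is rational and is computed in time $\operatorname{poly}(p,\log N)$ from the formulas for sums of powers.

**Lemma 3.1.** *Let $Y$ be symmetric on a space $\mathcal Y$, with $\|Y\|\le2$. Let $B=X_I\otimes1+\sigma\otimes Y$, or let $B=X_I\otimes\sigma'+1\otimes Y$ with a symmetric involution $\sigma'$ that anticommutes with $Y$. Let $\widehat B$ be the compression of $B$ to $\mathcal P_I\otimes\mathcal Y$. Then, for $\mu\in[m,3]$, end vectors $e$ and unit vectors $f\in\mathcal Y$,*
$$\|(B+i\mu)^{-1}(e\otimes f)-(\widehat B+i\mu)^{-1}(e\otimes f)\|\le\delta:=CNm^{-4}3^{-p}.$$
*Moreover, $\log|\det(B+im)|=\Phi(X_I,Y)$ and $\log|\det(\widehat B+im)|=\Phi(\widehat X_I,Y)$.*

*Proof.* In both cases $B^2=X_I^2\otimes1+1\otimes Y^2$, and likewise for $\widehat B$. This gives the last assertion. It also gives
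$$w:=(B+i\mu)^{-1}(e\otimes f)=(B-i\mu)(X_I^2\otimes1+1\otimes Y^2+\mu^2)^{-1}(e\otimes f).$$
Decompose $f$ into eigenvectors of $Y^2$. Lemma A.1 shows that $w$ has distance at most $CNm^{-3}3^{-p}$ from $\mathcal P_I\otimes\mathcal Y$. Since $|\langle(B+i\mu)v,v\rangle|\ge m\|v\|^2$, Céa's lemma bounds the Galerkin error by $C/m$ times this distance. ∎

### 3.2. Rectangles

Call a symmetric operator of norm at most $2$ *small* if it is given, in some basis, by a rational matrix of polynomial size.

**Lemma 3.2.** *Let $X_1$ and $X_2$ have order at most $N$, and let each be small or a direct sum of polynomially many matrices $X_I$ with intervals $I$. Then $\Phi(X_1,X_2)$ can be computed in polynomial time with error at most $(N/m)^C3^{-p}$.*

*Proof.* Put $\varphi(X,\mu)=\log|\det(X+i\mu)|$. For $X=X_I$ this depends only on $|I|$ and $\mu$. Split $I=I_1\cup\{x\}\cup I_2$ at its middle. Let $X^\sharp$ be the compression of $X_I$ to $\mathcal P_{I_1}\oplus\mathbb R^{\{x\}}\oplus\mathcal P_{I_2}$.

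The Schur complements of $X_I+i\mu$ and $X^\sharp+i\mu$ at $x$ have modulus at least $\mu$. They differ by at most $2\delta$, by Lemma 3.1 with $Y=0$. Thus, for $\mu\in[m,3]$,
$$\varphi(X_I,\mu)=\varphi(X^\sharp,\mu)+\sum_{j=1,2}\bigl(\varphi(X_{I_j},\mu)-\varphi(\widehat X_{I_j},\mu)\bigr)+O(\delta/m).$$
When this is iterated, each generation involves at most two different lengths. We obtain $O(\log N)$ small matrices $A_j$ and integers $c_j$ with $\sum|c_j|\le3N$ such that
$$\varphi(X_I,\mu)=\sum_jc_j\varphi(A_j,\mu)+O(N\delta/m),\qquad\mu\in[m,3].$$
Now $\Phi(X_I,Y)$ is the sum of $\varphi(X_I,\sqrt{\upsilon^2+m^2})$ over the eigenvalues $\upsilon$ of $Y$. Applying the expansion in both arguments of $\Phi$ leaves only determinants of rational matrices of polynomial size. ∎

### 3.3. Wired polyominoes

Call a row or column a *separator* if it is within distance $2$ of a corner, a wire end or the starting point of a ray. The remaining rows and columns form maximal intervals, the *bands*. Regard the separators as intervals with one point. Let $\widehat H$ be the compression of $H$ to the sum of the spaces $\mathcal P_I\otimes\mathcal P_J$ over all blocks $I\times J\subset\Omega$. Its order is $\operatorname{poly}(n+|F|,p,\log N)$.

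**Proposition 3.3.** *One can compute, in time $\operatorname{poly}(n+|F|,p,\log N)$ for $m$ of bit size $O(p)$, a number $\Gamma$ with*
$$\bigl|\log|\det(H+im)|-\log|\det(\widehat H+im)|-\Gamma\bigr|\le(N/m)^C3^{-p}.$$
*For fixed separators, $\Gamma$ does not depend on the signs on the rays or on the entries for the wires.*

*Proof.* *Step 1: bands of columns.* Let $I$ be a band of columns with cross-section $\Sigma$. The diagonal block of $H$ on $I\times\Sigma$ is $X_I\otimes1+\sigma\otimes X_\Sigma$. It is coupled to the other cells only through the end vectors of $I$. Compress it to $\mathcal P_I\otimes\mathbb R^\Sigma$.

Before and after this compression, the regularized determinant is the product of the determinant of the block and that of a Schur complement. The two Schur complements have order at most $N^2$ and differ by $O(\delta)$ in norm, by Lemma 3.1. Their inverses have norm at most $1/m$, being blocks of resolvents of symmetric matrices. Hence the logarithm of the modulus of the determinant decreases by
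$$\Phi(X_I,X_\Sigma)-\Phi(\widehat X_I,X_\Sigma)+O(N^2\delta/m).$$
We treat all bands of columns in turn.

*Step 2: bands of rows.* All rows of a band $J$ now carry the same compressed row operator $X'$. It is small, and it anticommutes with the restriction $\sigma'$ of $\sigma$. The diagonal block is $X'\otimes1+\sigma'\otimes X_J$, which is the second case of Lemma 3.1. As in Step 1, the decrease is $\Phi(X_J,X')-\Phi(\widehat X_J,X')+O(N^2\delta/m)$.

*Step 3: summation.* After all bands have been treated, we have reached $\widehat H$. Let $\Gamma$ be the sum of the $\Phi$-terms, evaluated by Lemma 3.2. Wires do not enter these terms. A ray changes $X'$ only by conjugation with the sign that is $-1$ to the right of the ray. ∎

Our reference quantity is
$$\Theta(\Omega):=|\det(H^0_\Omega+im_0)|^{1/2},\qquad m_0:=N^{-7}.$$

**Corollary 3.4.** *If $|a_f|\le b$ for all wires, then*
$$|\det(H+im_0)|^{1/2}\le\Theta(\Omega)\exp\bigl((1+b)\operatorname{poly}(n+|F|,\log N)\bigr).$$
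*Furthermore, $|\log\Theta(\Omega\setminus U)-\log\Theta(\Omega)|\le C|U|\log N$ for $U\subset\Omega$.*

*Proof.* Apply Proposition 3.3 to $H$ and to $H^0_\Omega$, with the same separators and $p=O(\log N)$. The number $\Gamma$ cancels. The singular values of the two compressed, regularized matrices lie in $[m_0,5+e^b]$, which gives the first claim.

Deleting a cell multiplies $\Theta^2$ by the modulus of a diagonal entry of $(H^0_\Omega+im_0)^{-1}$. This modulus lies in $[m_0/17,1/m_0]$. ∎

## 4. A lower bound for the number of tilings

### 4.1. Rerouting trees in a rectangle

The combinatorial part of the following lemma is closely related to the theorem of Robertson and Seymour on disjoint paths across a disc [16].

**Lemma 4.1.** *Let $R$ be a rectangular grid graph with sides at most $N$ and side ratio at most $9$. Let $C_1,\dots,C_r$ be disjoint subtrees of $R$. Let $Q_i\subset C_i$ be nonempty sets of boundary vertices of $R$, called terminals, with $t$ terminals in all. Then there are disjoint vertex sets $R_i\supset Q_i$ in $R$ with the following property. For $s,s'\in Q_i$, simple random walk on $\mathbb Z^2$ from $s$ reaches $s'$ before leaving $R_i$ with probability at least $\exp(-Ct^3\log^2N)$.*

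*Proof.* Put $M=400t$. If a side of $R$ is shorter than $M$, take $R_i=C_i$. Assume otherwise.

*Step 1: a tree that records the pattern.* Enlarge the $C_i$ to a spanning forest of $R$. Place $R$ inside a disc and join each terminal to the boundary circle by a spike. The spikes cut the collar around $R$ into $t$ *gaps*. Call the components of the complement of the forest and its spikes *regions*.

Let $\mathcal T$ be the bipartite incidence graph of the $C_i$ and the regions. It is a tree with $t$ edges. If $s\ne s'$ are terminals of $C_i$, then the gaps on the two arcs between $s$ and $s'$ lie in different components of $\mathcal T-C_i$.

*Step 2: boxes.* Bisect longer sides, starting from $R$, until each box is a single vertex or has longer side at most $1/M$ times its distance from the terminals. Distances are taken in the maximum norm. This gives $O(t^3\log N)$ boxes, and terminals are boxes by themselves.

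Consider a chain of at most $t$ boxes, with consecutive boxes at distance at most $1$. Suppose that one of them has more than one vertex, and let $d\ge2M$ be its distance from the terminals. By induction along the chain, all its boxes have sides at most $3d/M$. The chain therefore lies in a rectangle with sides less than $d/100$. This rectangle contains no terminal, and its intersection with the boundary of $R$ is connected or empty.

*Step 3: a coloring of the boxes.* Let $\mathcal K$ be the bipartite graph that joins each box to the unit squares of $R$ and the gaps that it touches. Define a map $g$ into $\mathcal T$ by sending each terminal to its tree and each gap to its region.

This map does not increase distances. It suffices to check a path in $\mathcal K$ of length less than $t$ between two such nodes, with no such node in between. If all its boxes are single vertices, the trees and regions containing its nodes form a walk in $\mathcal T$ of the same length. Otherwise Step 2 shows that both ends of the path are the same gap.

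We extend $g$ one node at a time, without increasing distances, so that boxes go to trees and all other nodes go to regions. For a new node $x$, the balls in $\mathcal T$ with centers $g(z)$ and radii $\operatorname{dist}_{\mathcal K}(x,z)$ intersect pairwise. As subtrees of a tree, they have a common node. If that node has the wrong type, then by parity all its neighbors lie in the balls as well. The final map $g$ sends adjacent nodes to adjacent nodes. Let $R_i$ be the union of the boxes mapped to $C_i$.

*Step 4: connectivity.* Suppose $s,s'\in Q_i$ are not connected in $R_i$. By planar duality, a path in $R\setminus R_i$, with diagonal steps allowed, joins the two boundary arcs between $s$ and $s'$. Consecutive vertices of this path share a unit square. Hence their images, and the images of the gaps at its two ends, lie in one component of $\mathcal T-C_i$. This contradicts Step 1.

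*Step 5: the random walk.* Boxes have side ratio at most $9$. In a box with longer side $L$, the kernel of the continuous-time walk killed on exit is a product of two sine series. As $|\sin j\theta|\le j|\sin\theta|$, the first term of each series dominates at time $CL^2$. At that time every entry of the kernel is at least $cL^{-6}$.

The walk thus passes from any vertex of a box to any other, without leaving the box, with probability at least $N^{-C}$. Following a simple sequence of adjacent boxes in $R_i$ from $s$ to $s'$ completes the proof. ∎

### 4.2. Tilings from forests

Let $V$, $V^*$ and $E$ be the sets of cells of $\Omega$ with two even coordinates, with two odd coordinates, and of white color, respectively. Each white cell is the midpoint of an edge of the lattice $(2\mathbb Z)^2$ and of the dual edge. We identify it with these edges. A domino that covers $v\in V$ defines an *arrow* from $v$ along such an edge, as in Temperley's correspondence [10]. The head of the arrow may lie outside $\Omega$.

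Let $E_{\rm out}$ be the set of white cells outside $\Omega$ that are adjacent to $V^*$. Let $V_{\rm sp}$ be the set of cells in $V$ that are adjacent to $E_{\rm out}$. Each cell of $V_{\rm sp}$ belongs to a corner block, so $|V_{\rm sp}|\le4n$.

For $E_0\subset E$, let $\mathcal G(E_0)$ be the plane graph with vertex set $(2\mathbb Z)^2$ and edge set $E_0\cup E_{\rm out}$. Call a face *bad* if it is simply connected and all dual sites in it belong to $\Omega$.

**Lemma 4.2.** *Let $|E|=|V|+|V^*|$. A matching of $V$ onto $E_0\subset E$ extends to a tiling if and only if $\mathcal G(E_0)$ has no bad face.*

*Proof.* By counting, it extends if and only if $V^*$ can be matched into $E\setminus E_0$. View $E\setminus E_0$ as a set of dual edges on $V^*$, some of which have only one end in $V^*$. The vertices of a graph can be matched to incident edges if and only if no component is a tree without such half-edges. Each face of $\mathcal G(E_0)$ retracts onto the dual graph it contains. Hence these exceptional components correspond exactly to the bad faces. ∎

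**Proposition 4.3.** *If $U\subset\Omega$ and $\Omega\setminus U$ is tileable, then*
$$-\kappa(\Omega)\operatorname{poly}(n+|U|,\log N)\le\log\frac{Z(\Omega\setminus U)}{\Theta(\Omega)}\le\operatorname{poly}(n+|U|,\log N).$$

The linear dependence on $\kappa(\Omega)$ will be essential in Section 6.

*Proof.* By Lemma 2.1(2) and Corollary 3.4 we may assume $U=\emptyset$. The upper bound follows from (2.1) and Corollary 3.4. We prove the lower bound.

*Step 1: a tiling with a simple skeleton.* Take a tiling of $\Omega^-$ and expand it to a tiling $\tau$ of $\Omega$ as in the proof of Lemma 2.2, inserting first columns and then rows. Call the rows and columns of $\Omega^-$ *original*. In $\tau$, horizontal dominoes occur only in original rows. A cell in an original row and an inserted column is covered horizontally.

Let the *skeleton* consist of the cells of $V$ in an original row or column, together with their arrows. These arrows run along original rows and columns, and they end in the skeleton or outside $\Omega$. The skeleton contains $V_{\rm sp}$. It also contains every cycle of arrows, since a cycle has a horizontal arrow.

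*Step 2: terminals and roots.* Partition $\Omega$ into $\kappa(\Omega)$ fat rectangles. The cells of $V$ in any one of them form a grid graph $R$ with side ratio at most $9$. A vertex of $R$ is a *terminal* if it lies in $V_{\rm sp}$ or on a skeleton edge whose other end is not in $R$. Terminals lie on the boundary of $R$, and there are $O(n^2)$ of them in each $R$.

No cycle of arrows lies inside $R$, because an innermost one would bound a bad face. The skeleton thus meets $R$ in disjoint trees $C_i$. Each $C_i$ has exactly one vertex whose arrow leaves $R$, and we call this terminal its *root*. Let $V_{\rm rt}$ be the set of all roots. Apply Lemma 4.1 in each $R$ to obtain sets $R_i$.

Consider the spanning forests on $V$, with edges in $E$, that are rooted at $V_{\rm rt}$ and at the outside of $\Omega$. The arrows of $\tau$ show that such forests exist. Let $\mathcal N$ be their number. Call a forest *good* if, for every $i$, the paths from the terminals of $C_i$ stay in $R_i$ and end at the root of $C_i$.

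By Wilson's theorem [19], a uniform forest is generated by running loop-erased random walks from the vertices, in any order, until they hit the part already built. Start with the terminals. Each edge of $R$ is taken with probability at least $1/4$. Lemma 4.1 therefore shows that the number of good forests is at least
$$\mathcal N\exp\bigl(-\kappa(\Omega)\operatorname{poly}(n,\log N)\bigr). \tag{4.1}$$

*Step 3: each good forest gives a tiling.* Match each root as in $\tau$, and each other cell of $V$ to its parent edge in the forest. The arrow of a root ends at a terminal of another rectangle or outside $\Omega$, so its edge is not in the forest. We obtain a matching of $V$ onto a set $E_0'$. Let $E_0$ be the corresponding set for $\tau$.

In $\mathcal G(E_0)$, the cells of $V$ outside the skeleton form pendant trees, since they are not in $V_{\rm sp}$. In $\mathcal G(E_0')$ the same holds for the cells that are not on paths from terminals. Deleting pendant trees does not affect whether a face is bad.

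After this deletion, the two graphs agree outside the disjoint discs $D_R$ obtained by enlarging the convex hull of each $R$ by $1/2$. Inside $D_R$, both are forests that meet $\partial D_R$ in the same points and connect the same subsets of these points. Every tree reaches $\partial D_R$. The complement of such a forest consists of discs, and the arcs of $\partial D_R$ that each disc touches are determined by the connection pattern.

The faces of the two graphs are thus glued from the same pieces in the same way. All dual sites in $D_R$ belong to $\Omega$. Hence $\mathcal G(E_0')$ has no bad face, and Lemma 4.2 provides a tiling. Different forests give different tilings, so $Z(\Omega)$ is at least (4.1).

*Step 4: comparison of $\mathcal N$ with $\Theta$.* Let $K$ be the white-by-black block of $H^0_\Omega$. Then $K=(\partial,\partial^*)$, where $\partial$ and $\partial^*$ are oriented incidence matrices with columns $V$ and $V^*$. Both are totally unimodular. Put $\Delta=\partial^\top\partial$, and write $\Delta[Y]$ for its principal submatrices. The matrix-tree theorem gives $\mathcal N=\det\Delta[V\setminus V_{\rm rt}]$. Since every vertex is joined to a root or to the outside, $\|\Delta[V\setminus V_{\rm rt}]^{-1}\|\le|\Omega|^2$.

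Delete $j$ rows and a set $J$ of $j$ columns from $K$. By Laplace expansion and the Cauchy–Binet formula, the resulting minor has modulus at most $\det\Delta[V\setminus J]$. The inequalities of Fischer and Hadamard and Jacobi's identity give
$$\det\Delta[V\setminus J]\le4^{|V_{\rm rt}|}\det\Delta[V\setminus(J\cup V_{\rm rt})]\le4^{|V_{\rm rt}|}|\Omega|^{2j}\mathcal N .$$
Expanding in squares of minors, we conclude that
$$\Theta(\Omega)^2=\det(K^\top K+m_0^2)\le16^{|V_{\rm rt}|}\mathcal N^2\sum_{j\ge0}(m_0|\Omega|^3)^{2j}\le2\cdot16^{|V_{\rm rt}|}\mathcal N^2 .$$
Since $|V_{\rm rt}|\le Cn^2\kappa(\Omega)$, this and (4.1) prove the claim. ∎

### 4.3. Counting in the absence of long pipes

**Proposition 4.4.** *Given $(\Omega,F,a)$ with rational $a$, and a bound $\kappa\ge\kappa(\Omega)$, one can decide whether $Z(\Omega,F,a)=0$ and, if not, compute its logarithm to accuracy $\varepsilon$. The time is polynomial in $\kappa$, $|F|$, $\log N$, $\log(1/\varepsilon)$ and the bit size of $a$.*

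*Proof.* *Step 1: feasible sets of wires.* Regard each row and column through a wire end as a run of its own. Shorten the other runs as in Section 2.2, with $n+8|F|$ in place of $n$, and keep the wires as additional edges. This gives a bipartite graph $G$ of polynomial size. By Lemma 2.2, $\Omega\setminus U(S)$ is tileable if and only if some perfect matching of $G$ uses exactly the wires in $S$. In particular, we can test whether $Z(\Omega,F,a)=0$.

*Step 2: bounded weights.* By Proposition 4.3, the nonzero numbers $Z(\Omega\setminus U(S))$ are within a factor $e^P$ of each other, with $P=\operatorname{poly}(\kappa,|F|,\log N)$. Apply Lemma B.1 to $G$ with an integer $D\ge P+|F|+\log(C/\varepsilon)$. It yields polynomially bounded weights $a'$ and numbers $w,w'$ such that
$$|e^{-w}Z(\Omega,F,a)-e^{-w'}Z(\Omega,F,a')|\le e^{P-D}2^{|F|}e^{-w}Z(\Omega,F,a).$$
After rounding, we may thus assume that the $e^{a_f}$ are rationals of polynomial bit size.

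*Step 3: removal of the regularization.* Let $s_{\min}$ be the smallest singular value of $H$. Then
$$|\det H|\le s_{\min}|\det(H+im_0)|/m_0 .$$
By (2.1), Proposition 4.3 and Corollary 3.4, $\log(1/s_{\min})$ is polynomially bounded. Moreover,
$$0\le\log|\det(H+im)|-\log|\det H|\le N^2m^2/s_{\min}^2 .$$
It therefore suffices to apply Proposition 3.3 with a polynomially large $p$ and a power of two $m$ of polynomial bit size. The number $|\det(\widehat H+im)|^2$ is rational and is computed exactly. ∎

## 5. Long pipes

### 5.1. The transfer matrix

Consider a horizontal pipe with rows $1,\dots,W$. The *state* at a vertical cut is the set $S$ of rows in which a domino crosses it. Its *flux* is the number of even rows in $S$ minus the number of odd rows in $S$.

Let $T(S,S')$ be the number of tilings of two columns with $S$ deleted from the first and $S'$ from the second. Then $T^\ell$ describes $2\ell$ columns. This is the square of Lieb's transfer matrix [11]; for its decomposition by flux, see also [15].

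Encode $S$ by the set of *particles* $u=(S\cap\text{even})\cup(\text{odd}\setminus S)$. At the cut between the two columns, use the same rule with the parities exchanged. A state of flux $q$ has $r=r_0+q$ particles, where $r_0=\lceil W/2\rceil$.

Inspection of a single cell shows that tilings correspond bijectively to the following motions. In the first column, each particle stays or hops from an odd row to an adjacent even row. In the second, it stays or hops from an even row to an adjacent odd row. Particles never collide, and the hops are the vertical dominoes. In particular, flux is conserved.

These motions preserve the order of the particles. Hence $T(u,v)$ is the minor with rows $u$ and columns $v$ of $M=(1+P)(1+P^\top)$, where $P$ is the matrix of hops from odd to even rows. Put
$$\theta_j=\frac{\pi j}{W+1},\qquad\rho_j=\cos\theta_j+\sqrt{1+\cos^2\theta_j},\qquad z_j=\rho_j^2 .$$
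A direct computation shows that $M$ has the eigenvalues $z_1>\dots>z_W$, with eigenvectors
$$\psi_j(y)=\begin{cases}\rho_j\sin(y\theta_j),&y\text{ odd},\\ \sin(y\theta_j),&y\text{ even}.\end{cases}$$
We write $\lambda_q=z_1\cdots z_r$. For a set $J$ of $r$ indices, let $z_J=\prod_{j\in J}z_j$ and $d(J)=\sum_{j\in J}j-r(r+1)/2$.

**Lemma 5.1.** *Let $k\ge4$, $|q|\le k$, $0\le r=r_0+q\le W$ and $\eta\in(0,1/2)$.*

1. *For $|J|=r$ we have $z_J\le\lambda_q\exp(-c\,d(J)/(kW))$.*
2. *If $q'$ lies between $0$ and $q$, then $\lambda_q\le\lambda_{q'}$. If also $|q|=k$ and $|q'|\le k/2$, then $\lambda_q\le e^{-ck^2/W}\lambda_{q'}$.*
3. *There is a positive function $\Psi$ such that, for $\ell\ge CkW\log(2W/\eta)$ and all states $u,v$ of flux $q$,*
$$T^\ell(u,v)=\lambda_q^\ell\,\Psi(u)\Psi(v)\,e^{\pm\eta}.$$

*Proof.* Both $z_j$ and $\log z_j$ are increasing, bi-Lipschitz functions of $\cos\theta_j$.

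(1) Pair the indices $h\le r$ missing from $J$ with the indices $j>r$ in $J$. The differences $j-h$ add up to $d(J)$. The angle $(\theta_h+\theta_j)/2$ has distance at least $c/k$ from $0$ and $\pi$. Hence $\cos\theta_h-\cos\theta_j\ge c(j-h)/(kW)$, and (1) follows.

(2) We have $z_j\ge1$ exactly for $j\le r_0$, and $|\log z_j|\ge c|j-(W+1)/2|/W$. Summation gives the claim.

(3) *Step 1: the extreme states.* By the Cauchy–Binet formula,
$$T^\ell(u,v)=\sum_{|J|=r}z_J^\ell\Psi_J(u)\Psi_J(v),\qquad\Psi_J(u)=\det\bigl(\psi_j(y)/\|\psi_j\|\bigr)_{y\in u,\,j\in J}.$$
Let $u_-=\{1,\dots,r\}$ and $u_+=\{W-r+1,\dots,W\}$.

Since $2\cos\theta_j=\rho_j-\rho_j^{-1}$, the quotient $\psi_j(y)/\sin\theta_j$ is a Laurent polynomial in $\rho_j$. As $y=1,2,3,4,\dots$, these polynomials introduce the powers $\rho,\rho^{-1},\rho^3,\rho^{-3},\dots$ one at a time, with coefficients $\pm1$. For the rows counted from the top, the same holds up to signs, possibly after replacing $\rho$ by $1/\rho$ and multiplying by $\rho$. We thus obtain Vandermonde determinants:
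$$|\Psi_J(u_\pm)|=\prod_{j\in J}\frac{\rho_j^{\nu_\pm}\sin\theta_j}{\|\psi_j\|}\prod_{i,j\in J,\ i<j}(z_i-z_j),\qquad|\nu_\pm|\le W+1 .$$

Replace an index $j\in J$ by $j+1\notin J$. The first product grows by a factor of at most $C$. In the second, the factors with an index greater than $j+1$ decrease. The factor with index $i<j$ is multiplied by
$$1+\frac{z_j-z_{j+1}}{z_i-z_j}\le1+\frac C{j-i}.$$
Here we used the product formula for differences of cosines and the inequality $\sin(t\theta)\ge t\sin\theta$ for $t\in[0,1]$, $\theta\in[0,\pi]$. Each such move therefore costs a factor of at most $(2W)^C$.

The set $J$ is reached from $\{1,\dots,r\}$ in $d(J)$ moves, and at most $2^d$ sets have $d(J)=d$. By (1), the term $J=\{1,\dots,r\}$ gives each of the four numbers $T^\ell(u_\pm,u_\pm)$ up to a factor $e^{\pm\eta/16}$. In particular they are positive, and
$$\frac{T^\ell(u_+,u_+)\,T^\ell(u_-,u_-)}{T^\ell(u_+,u_-)\,T^\ell(u_-,u_+)}\le e^{\eta/4}. \tag{5.1}$$

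*Step 2: all states.* Describe a motion by the position of the $i$th particle at each time. Two allowed moves never cross. The motions therefore form a distributive lattice under pointwise minimum and maximum.

Let $\alpha$ lead from $u_-$ to $u_+$, let $\beta$ lead from $u_+$ to $u_-$, and let $\omega_u$ be the motion that rests at $u$. Then $(\omega_u\wedge\beta)\vee(\omega_v\wedge\alpha)$ leads from $u$ to $v$. So all entries of $T^\ell$ with flux $q$ are positive.

Daykin's inequality [3] states that $|\mathcal A||\mathcal B|\le|\mathcal A\wedge\mathcal B||\mathcal A\vee\mathcal B|$ for subsets of a finite distributive lattice. For $u\le u'$ and $v\le v'$ it yields
$$T^\ell(u,v')\,T^\ell(u',v)\le T^\ell(u,v)\,T^\ell(u',v').$$
Hence the ratio
$$\frac{T^\ell(u,v)\,T^\ell(u_-,u_-)}{T^\ell(u,u_-)\,T^\ell(u_-,v)}$$
is nondecreasing in $u$ and in $v$. By (5.1) it lies in $[1,e^{\eta/4}]$, so $T^\ell(u,v)=f(u)g(v)e^{\pm\eta/4}$ with positive $f$ and $g$.

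Let $\Psi$ be the positive unit eigenvector of $T$ for $\lambda_q$. Up to factors $e^{\pm\eta/4}$ we have $\lambda_q^\ell\Psi=\langle g,\Psi\rangle f$, $\lambda_q^\ell\Psi=\langle f,\Psi\rangle g$ and $\lambda_q^\ell=\langle f,\Psi\rangle\langle g,\Psi\rangle$. These relations prove (3). ∎

### 5.2. Replacement of a pipe by wires

Consider $2\ell\le N$ columns of a pipe, and put $\ell_0=W\lceil Ck\log(2N/\eta)\rceil$. Keep a *stub* of $2\ell_0$ columns at each end and delete the columns in between. Join the stubs by wires in the rows $1,\dots,\min\{W,2k\}$. This replaces $T^\ell$ by
$$T_a(S',S'')=\sum_Se^{a(S)}\,T^{\ell_0}(S',S)\,T^{\ell_0}(S,S''), \tag{5.2}$$
where $S$ runs over the subsets of these rows. The matrix $T_a$ conserves flux and vanishes on states of flux $|q|>k$.

Let $S_q$ consist of the first $q$ even rows if $q\ge0$, and of the first $|q|$ odd rows if $q<0$.

**Lemma 5.2.** *There is $P_1=\operatorname{poly}(k,\log(N/\eta))$ such that the following holds if $\ell\ge P_1W$. One can compute in polynomial time rational weights $a$ and a rational number $\gamma$ such that, on states of flux $|q|\le k$,*
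$$T_a=e^{\gamma\pm CN\eta}\,T^\ell\quad\text{entrywise}.$$
*The same holds for the single term $S=S_q$ of (5.2). Moreover,*
$$|a(S_q)-(\ell-\ell_0)\log(\lambda_q/\lambda_0)|\le P_1 .$$

*Proof.* Put $L=\ell-\ell_0$ and $g(S)=\log T^{\ell_0}(S,S)$. The number $e^{g(S)}>0$ counts the tilings of a $W\times2\ell_0$ rectangle with at most $4k$ cells deleted. By Proposition 4.3, all $g(S)$ lie within $P=\operatorname{poly}(k,\log(N/\eta))$ of each other. By Proposition 4.4, each can be computed in polynomial time.

By Lemma 5.1(3), the term $S$ of (5.2), of flux $q$, equals
$$\lambda_q^{\ell_0}\,\Psi(S')\Psi(S'')\,e^{a(S)+g(S)\pm3\eta}. \tag{5.3}$$
Choose the weights successively so that, for all $q$ that occur,
$$a(S_q)+g(S_q)=g(\emptyset)+L\log(\lambda_q/\lambda_0).$$
With $\gamma=g(\emptyset)-L\log\lambda_0$, the term $S_q$ is then $e^{\gamma\pm4\eta}T^\ell(S',S'')$. The last assertion of the lemma follows as well.

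Each $a_y$ is within $P$ of $b_y$, where $b_{2j}=L\log z_{r_0+j}$ and $b_{2j-1}=-L\log z_{r_0-j+1}$. For $S$ of flux $q$ we have $b(S)=L\log(z_J/\lambda_0)$ with a set $J$ of $r_0+q$ indices, and $d(J)=0$ only for $S=S_q$. By Lemma 5.1(1) and (5.3), every other term is smaller than the term $S_q$ by a factor
$$\exp\bigl(-cL/(kW)+(4k+1)P+6\eta\bigr).$$
There are at most $4^k$ terms. If $P_1$ is large enough, the other terms contribute a relative error of at most $\eta$.

It remains to compute these numbers. The $z_j$ are explicit. By Lemma 5.1(3), $\log\lambda_0$ is within $2\eta$ of $\log T^{\ell_0+1}(\emptyset,\emptyset)-g(\emptyset)$, which Proposition 4.4 evaluates. The resulting error in $\gamma$ is $O(N\eta)$. ∎

## 6. Counting the tilings of general polyominoes

We now state the principal result of the paper.

**Theorem 6.1.** *There is a deterministic algorithm with the following property. Let $\Omega\subset\{1,\dots,N\}^2$ be any polyomino, given by its $n$ corners, and let $\varepsilon\in(0,1/2)$. The algorithm decides whether $Z(\Omega)=0$ and otherwise returns a rational number $\zeta$ with*
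$$|\zeta-\log Z(\Omega)|\le\varepsilon .$$
*It uses $\operatorname{poly}(n,\log N,\log(1/\varepsilon))$ bit operations.*

*Proof.* Tileability is decided on $\Omega^-$. Assume $Z(\Omega)>0$. We use parameters $k$ and $A$, to be fixed in this order, and $\eta=c\varepsilon/(nN)$.

*Step I: the wired polyomino.* There are at most $2n$ maximal pipes of aspect ratio greater than $A$, and they are disjoint. From each, discard one or two columns (or rows) at both ends, so that a *core* of width $W_i$ and even length $2\ell_i$ remains. Let $\Omega^\circ$ be $\Omega$ without the cores.

For $A\ge\operatorname{poly}(k,\log(N/\eta))$, Lemma 5.2 applies to each core, and $\ell_i-\ell_{0,i}\ge AW_i/4$. Applying it to all cores gives a wired polyomino $(\Omega',F,a)$. Let $\gamma$ be the sum of the constants from that lemma.

Both $\Omega^\circ$ and $\Omega'$ have at most $9n$ corners. A pipe of $\Omega'$ either runs across a stub, and is then shorter than it is wide, or is a pipe of $\Omega$ that avoids the deleted cells. So all pipes of $\Omega'$ have aspect ratio at most $A$, and
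$$\kappa(\Omega')\le CAn^3\log N. \tag{6.1}$$

A tiling $\tau$ of $\Omega$ has a vector $q(\tau)$ of fluxes, one for each core. Let $Z_q$ count the tilings with flux vector $q$. Let $S_q\subset F$ be the union of the sets $S_{q_i}$, and let $\|q\|$ be the maximum norm. Sum over the states at the ends of the cores. The entrywise bounds of Lemma 5.2 give
$$\sum_{\|q\|\le k}Z_q=e^{-\gamma\pm\varepsilon/8}Z(\Omega',F,a), \tag{6.2}$$
$$Z_q=e^{-\gamma+a(S_q)\pm\varepsilon/8}Z(\Omega'\setminus U(S_q))\quad\text{if }\|q\|\le k\text{ and each }q_i\text{ is the flux of a state}. \tag{6.3}$$
It remains to show that the tilings with $\|q\|>k$ are negligible.

*Step II: reduction of the flux.* Put $n_1=(9n)^2$ and require $k\ge2n_1$. We claim that if $Z_q>0$, then $Z_{q'}>0$ for some $q'$ with $\|q'\|\le n_1$ and each $q_i'$ between $0$ and $q_i$.

The set $\Omega^\circ$ splits into at most $n_1$ rectangles. It therefore has a matching $\tau_0$ that misses at most $n_1$ cells. Form a network from $\Omega^\circ$ by replacing each core with two nodes, one for each end, joined by an arc.

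A tiling $\tau$ with flux vector $q$ defines a flow in this network. Each domino that meets $\Omega^\circ$ carries one unit from black to white, and the arc of core $i$ carries $\pm q_i$. The matching $\tau_0$ likewise defines a flow, which vanishes on these arcs. Decompose the difference of the two flows into at most $n_1$ simple paths and some cycles, all following the direction of the difference on every edge.

Add only the paths to the flow of $\tau_0$. On every edge, the result lies between the two flows, and it has the same divergence as the flow of $\tau$. It thus covers each cell of $\Omega^\circ$ exactly once. At the two ends of core $i$ it leaves states of equal flux $q_i'$, with the required properties. By Lemma 5.1(3), the cores can be tiled with these states. This proves the claim.

*Step III: tilings with $\|q\|=k$.* By (6.1) and Proposition 4.3, there is $P_0=\operatorname{poly}(n,\log N)$, independent of $k$ and $A$, such that
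$$\log Z(\Omega'\setminus U)\ge\log\Theta(\Omega')-AP_0$$
whenever $|U|\le4nn_1$ and $\Omega'\setminus U$ is tileable.

Let $\|q\|=k$ and $Z_q>0$, and take $q'$ from Step II. Apply (6.3) to $q$ and to $q'$. For $q'$ use the lower bound just stated, and for $q$ use the upper bound of Proposition 4.3, which does not involve $\kappa$. The weights are controlled by Lemma 5.2 and Lemma 5.1(2). We obtain
$$\log Z_q-\log Z_{q'}\le-cAk^2+AP_0+P_2,$$
where $P_2=\operatorname{poly}(n,k,\log(N/\eta))$ is independent of $A$.

Fix $k=\operatorname{poly}(n,\log N)$ with $k\ge2n_1$ and $ck^2\ge P_0+1$. Then fix a polynomially bounded $A$ that meets the requirement of Step I and satisfies
$$A\ge P_2+2n\log(2k+1)+\log(8N^2/\varepsilon).$$
Let $Z_<$, $Z_=$ and $Z_>$ count the tilings with $\|q\|<k$, $\|q\|=k$ and $\|q\|>k$. There are at most $(2k+1)^{2n}$ vectors with $\|q\|=k$, so
$$Z_=\le\frac{\varepsilon}{8N^2}Z_<. \tag{6.4}$$
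By Step II, $Z_<>0$.

*Step IV: tilings with $\|q\|>k$.* Take tilings $\tau,\tau'$ with $\|q(\tau)\|<k<\|q(\tau')\|$. Their superposition consists of double edges and disjoint simple cycles. Order the cycles by a fixed rule, and exchange the two tilings along one cycle after another. This leads from $(\tau,\tau')$ to $(\tau',\tau)$.

One exchange alters $q_i$ by the signed number of crossings of the cycle with a cut through pipe $i$. This is a difference of two winding numbers of a simple closed curve, so it is $0$ or $\pm1$. Hence some intermediate pair has a first tiling with $\|q\|=k$. That pair and the number of exchanges performed determine $(\tau,\tau')$. Therefore
$$Z_<Z_>\le N^2Z_=\,Z(\Omega),$$
and (6.4) gives $Z_>\le(\varepsilon/8)Z(\Omega)$.

*Step V: conclusion.* By (6.2) and Step IV,
$$|\log Z(\Omega)+\gamma-\log Z(\Omega',F,a)|\le\varepsilon/2 .$$
We have $|F|\le4nk$, and $\kappa(\Omega')$ is polynomially bounded by (6.1). Proposition 4.4 computes $\log Z(\Omega',F,a)$ to accuracy $\varepsilon/2$ in polynomial time. ∎

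**Corollary 6.2.** *Let $\Omega$ be tileable, and let $d$ disjoint dominoes in $\Omega$ be given. The probability that a uniformly random tiling contains all of them can be computed with relative error $\varepsilon$ in time $\operatorname{poly}(n,d,\log N,\log(1/\varepsilon))$.*

*Proof.* The probability is $Z(\Omega\setminus U)/Z(\Omega)$, where $U$ is the set of covered cells. The polyomino $\Omega\setminus U$ has at most $n+8d$ corners. Apply Theorem 6.1 twice. ∎

**Remark 6.3.** The relative error in Corollary 6.2 is attained even for probabilities as small as $e^{-cN}$, which occur in long pipes. The result is then returned as a logarithm.

## 7. Conclusions

We showed that the number of domino tilings of a polyomino in corner representation can be approximated deterministically in polynomial time, with only logarithmic dependence on the accuracy. This extends the polynomial time solvability established in [1] from deciding tileability to counting, for the same class of regions.

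We have not tried to optimize the degree of the polynomial, which is large, and we make no claim of practical efficiency. Regions with long diagonal sides, such as Aztec diamonds, have a number of corners proportional to their perimeter. For them the theorem gives no gain, and a polynomial time algorithm in terms of their polygonal outline would require further ideas.

## Appendix A. Univariate approximation

The following lemma is a discrete counterpart of the robust approximation of boundary layers on geometric meshes in [2, 13].

**Lemma A.1.** *Let $I$ be an interval of at most $N$ integers, $e$ an end vector and $\mu\in(0,4]$. Then $(X_I^2+\mu^2)^{-1}e$ and $X_I(X_I^2+\mu^2)^{-1}e$ have distance at most $CN\mu^{-3}3^{-p}$ from $\mathcal P_I$.*

*Proof.* Both vectors are combinations of $f=(X_I\pm i\mu)^{-1}e$, with coefficients of size at most $C/\mu$. We have $|f|\le1/\mu$, and
$$f(x+2)+f(x-2)=(2+\mu^2)f(x)\qquad\text{whenever }x\pm2\in I.$$
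Define $\omega>0$ by $2\cosh2\omega=2+\mu^2$. On each parity class, $f$ is then a combination of $e^{-\omega(x-\min I)}$ and $e^{-\omega(\max I-x)}$. Solving for the coefficients from the two extreme points of the class shows that they are at most $C\mu^{-2}$.

Let $[\alpha,\beta]$ be a piece of the geometric mesh. The complex disc about its midpoint with radius $3(\beta-\alpha)/2$ lies in the strip $\min I\le\operatorname{Re}x\le\max I$. There both exponentials have modulus at most $1$, whatever the value of $\omega$. By Cauchy's estimates, their Taylor polynomials of degree $p$ have error at most $3^{-p}$ on $[\alpha,\beta]$. ∎

## Appendix B. Reduction of large weights

**Lemma B.1.** *Let $G$ be a bipartite graph with $\nu$ vertices that has a perfect matching. Let $a$ be rational edge weights supported on a set $F$, let $w$ be the maximal weight of a perfect matching, and let $D>0$ be an integer. One can compute in polynomial time $w$, a number $w'$, and weights $a'$ supported on $F$ with $|a'|\le(\nu+1)D$, such that every perfect matching $\tau$ satisfies*
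$$a(\tau)-w=a'(\tau)-w'\qquad\text{or}\qquad\max\{a(\tau)-w,\ a'(\tau)-w'\}\le-D .$$

*Proof.* Linear programming duality provides, in polynomial time, a potential $\pi$ on the vertices with the following properties. Each edge $e$, with black end $x$ and white end $y$, has slack $s_e=\pi(x)-\pi(y)-a_e\ge0$. Every perfect matching satisfies $a(\tau)=w-\sum_{e\in\tau}s_e$.

Define $\pi'$ by sorting the values of $\pi$ and shrinking to $D$ every gap between consecutive values that exceeds $D$. For $e\notin F$ put $s_e'=\pi'(x)-\pi'(y)$, and for $e\in F$ put $s_e'=\min\{s_e,D\}$. In both cases $s_e'=s_e$ if $s_e<D$, and $s_e'\ge D$ otherwise.

The weights $a'_e=\pi'(x)-\pi'(y)-s'_e$ vanish outside $F$ and obey the stated bound. Let $w'$ be the sum of $\pi'$ over the black vertices minus its sum over the white vertices. Then $a'(\tau)=w'-\sum_{e\in\tau}s_e'$, and the claim follows. ∎
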